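\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}[proposition]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cR{\mathcal R}
\def\cY{\mathcal Y}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Transverse stability]{Transverse nonlinear stability of solitary waves of arbitrary amplitude for the KP-II-BBM equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that every line solitary wave of the KP-II extension of the Benjamin-Bona-Mahony equation is nonlinearly and asymptotically stable, on the plane and on every cylinder. The amplitude is arbitrary and no spectral assumption is made. The perturbation only has to be small in the norm conserved by the equation. This answers a question of Rousset and Tzvetkov. Since the equation is not integrable, the main difficulty is spectral. We overcome it by comparing a conserved flux on the real line with the flux of the jump of the eigenfunction at the complex poles of the wave. We also show that the result fails for the quartic nonlinearity.
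\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A solitary wave of a one-dimensional long wave model also solves the two-dimensional versions of that model. Kadomtsev and Petviashvili \cite{KP} predicted that the stability of such a line wave is decided by the relative sign of the longitudinal and the transverse dispersion. One half of this prediction is well understood. Rousset and Tzvetkov \cite{RT} proved nonlinear instability for a class of Hamiltonian equations with the KP-I sign, using neither integrability nor smallness of the wave. Their last example is an extension of the Benjamin-Bona-Mahony (BBM) equation. They observe in \cite[Section 8.5]{RT} that the physically relevant extension has the opposite sign,
\begin{equation}\label{KPBBM}
u_t-u_{txx}+u_x+(u^2)_x+\pa_x^{-1}u_{yy}=0,
\end{equation}
that it escapes their theory, and that its solitary waves might be stable.

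With this sign the Hamiltonian is infinitely indefinite, and much less is known. For the KP-II equation, the linearized problem can be solved explicitly thanks to integrability \cite{APS}. Nonlinear stability was proved by Mizumachi and Tzvetkov \cite{MT} on the cylinder, and by Mizumachi \cite{M1,M2} on the plane under localization or low frequency conditions on the perturbation. For non-integrable models, stability has been obtained for waves of small amplitude by comparison with KP-II. We refer to \cite{MS1,MS2} for the Benney-Luke equation, to \cite{RS2} for the Euler-Poisson system and, at the linear level, to \cite{RS1,GLP,Y} for water waves, a Camassa-Holm model and lattices. For large waves, the available results either assume spectral stability or concern only small transverse frequencies. The restriction is not merely technical. According to the asymptotic and numerical studies \cite{KTN,KT}, some waves which are stable in one dimension are transversally unstable in spite of the KP-II sign.

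Our goal is to prove that \emph{all} the solitary waves of \eqref{KPBBM} are stable, for both periodic and localized transverse perturbations. As far as we know, this is the first unconditional transverse stability theorem for solitary waves of arbitrary amplitude in a non-integrable equation of KP-II type. The perturbation is only assumed to be small, together with its $x$-derivative, in $L^2$. We also prove that unstable modes appear if $u^2$ is replaced by $u^4$. Hence no argument based only on the sign and on one-dimensional stability can succeed.

The heart of the proof is the exclusion of purely imaginary eigenvalues in an exponentially weighted space. In one dimension the corresponding eigenfunctions automatically decay, and Martel \cite{Ma} ruled them out by a virial identity, whose weight we shall use. At a nonzero transverse frequency there are two radiating modes with fluxes of opposite signs, and the eigenfunctions need not decay. We handle them by continuation up to the complex poles of the solitary wave. Analytic continuation has been used to exclude decaying eigenfunctions by Perelman \cite{P} and, for the generalized BBM equation, by Cuccagna, Del Santo and Maeda \cite{CDM}. The comparison of fluxes in Section \ref{secmono} seems to be new. In the nonlinear analysis we use the weighted spaces of Pego and Weinstein \cite{PW} and monotonicity estimates in the spirit of \cite{dBM,ED}. From Mizumachi \cite{M1,M2} we take the band-limited modulation parameters, their description by a viscous system, and the splitting of the remainder into a free solution and a localized part.

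Section \ref{secres} contains the statements. The linear analysis occupies Sections \ref{secODE} and \ref{secspec}, and the nonlinear analysis Sections \ref{sectools} and \ref{secnl}. The quartic equation is treated in the last section.

\section{Framework and results}\label{secres}

\subsection{The unperturbed model}
We set $M=1-\pa_x^2$, $J=\pa_xM^{-1}$ and $(f,g)=\int_\R fg\,dx$. Let
$$
Q(x)=\tfrac32\sech^2(x/2),\qquad Q''=Q-Q^2,\qquad \int Q=\int Q^2=6,\qquad \int Q'^2=\tfrac65 .
$$
For $c>1$, the BBM equation has the solitary wave $\phi_c(x-ct)$, where
$$
\phi_c(x)=(c-1)Q(\sqrt b\,x),\qquad b=1-1/c\in(0,1).
$$
We write $\phi=\phi_c$ and $L=cM-1-2\phi$. Then $L\phi'=0$ and $L\pa_c\phi=-M\phi$. The quantities
$$
I=\int\phi=\frac{6(c-1)}{\sqrt b},\quad K=\int\phi^2=\frac{6(c-1)^2}{\sqrt b},\quad N=\frac12(\phi,M\phi)=\frac K2\Big(1+\frac b5\Big)
$$
satisfy, with a dot for $d/dc$,
\begin{equation}\label{IN}
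(c-1)\frac{\dot I}{I}=\frac12+\frac b2\ <\ \frac34+\frac b2-\frac{b^2}{20}=(c-1)\frac{\dot N}{K}.
\end{equation}
We shall need the function and the constant
$$
\psi(x)=\int_{-\infty}^x\pa_c\phi-\frac{\dot I^2}{2\dot N}\phi(x),\qquad
\nu=\frac{I\dot I}{2\dot N}\Big(1-\frac{K\dot I}{I\dot N}\Big).
$$
By \eqref{IN}, $\dot I$, $\dot N$ and $\nu$ are positive. Since $\phi$ is even, we have
\begin{equation}\label{psi}
L\psi'=-M\phi,\quad(\phi',M\psi)=-\dot N,\quad(\pa_c\phi,M\psi)=0,\quad(\phi,\psi)=\nu\dot N .
\end{equation}

\subsection{The transversally perturbed model}
We consider \eqref{KPBBM} on $\R\times\Sigma$, where $\Sigma=\R$ or $\Sigma=\R/\ell\Z$. We may assume $\ell\ge1$, since a period can be replaced by a multiple. The $L^2$ norms on $\R\times\Sigma$ and on $\Sigma$ are denoted by $\|\cdot\|$. The natural phase space is
$$
H=\{v:\ \|v\|_H^2=\|v\|^2+\|v_x\|^2<\infty\}.
$$
For $\alpha>0$ we set $L^2_\alpha=e^{-\alpha x}L^2$ and $H^n_\alpha=e^{-\alpha x}H^n$. The norm of $L^2_\alpha$ is written $|\cdot|_\alpha$ in one variable and $\|\cdot\|_\alpha$ in two. On these spaces $\pa^{-1}f=-\int_x^\infty f$ is a bounded inverse of $\pa_x$. We always take $0<\alpha<\sqrt b$.

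Let $S(t)$ be the unitary group with symbol $\exp\big(-it\frac{\xi+k^2/\xi}{1+\xi^2}\big)$. If $\Phi=0$ or $\Phi=\phi_c(x-ct)$, we say that $u=\Phi+v$ solves \eqref{KPBBM} when
\begin{equation}\label{duh}
v(t)=S(t)v_0-\int_0^tS(t-t')J(2\Phi v+v^2)(t')\,dt'.
\end{equation}

\begin{proposition}\label{wp}
For $v_0\in H$, equation \eqref{duh} has a unique solution $v\in C(\R;H)\cap L^4_{loc}(\R;L^4)$. It depends continuously on $v_0$, and $\|v(t)\|_H$ is constant if $\Phi=0$. If $v_0\in\pa_xH^\infty$, then $\pa_x^{-1}v$ and $v_t$ belong to $C(\R;H^\infty)$, and the difference of the solutions associated with the two choices of $\Phi$ belongs to $C^1([0,\infty);H^\infty_\alpha)$.
\end{proposition}

For $\Phi=0$ on the plane, global well-posedness is due to Saut and Tzvetkov \cite{ST}. A short proof of the version above is given in Section \ref{sectools}.

\subsection{The linearized equation}
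In the frame $z=x-ct$ and at transverse frequency $k$, the linearization about $\phi$ is $v_t=A_kv$, where
$$
A_k=M^{-1}(\pa_zL+k^2\pa^{-1})
$$
acts on $L^2_\alpha(\R)$ with domain $H^1_\alpha(\R)$. By an \emph{unstable mode} we mean a nonzero $v\in L^2(\R)$ such that
\begin{equation}\label{mode}
\sigma Mv'=(Lv)''+k^2v
\end{equation}
for some real $k\neq0$ and some $\sigma$ with $\Re\sigma>0$.

\subsection{Statement of the results}

\begin{theo}[Transverse spectral stability]\label{thspec}
Let $c>1$ and $0<\alpha<\sqrt b$. For every real $k\ne0$, the operator $A_k$ has no spectrum in $\{\Re\sigma\ge0\}$, and $e^{tA_k}$ decays exponentially on $L^2_\alpha$. The spectrum of $A_0$ in this half-plane is $\{0\}$. In particular, there is no unstable mode.
\end{theo}

The assertion on $A_0$ is known \cite{MW,Ma}. Here is our main result.

\begin{theo}[Transverse nonlinear stability]\label{thnl}
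Let $1<c_1<c_0$. There exist $\delta_0>0$ and $C>0$, independent of $\Sigma$, with the following property. Let $\|v_0\|_H\le\delta_0$ and let $u$ be the solution of \eqref{KPBBM} with data $\phi_{c_0}+v_0$. Then there are functions $c(t,y)$ and $\gamma(t,y)$, with $c-c_0$ and $\gamma-c_0t$ in $C([0,\infty);H^\infty(\Sigma))$, such that
\begin{gather}
\sup_{t\ge0}\Big(\|u-\phi_{c_0}(x-\gamma)\|_H+\|c-c_0\|_{H^1(\Sigma)}+\|\gamma_y\|_{H^1(\Sigma)}\Big)\le C\|v_0\|_H,\label{orb}\\
\int_0^\infty\big(\|\gamma_t-c\|^2+\|c_t\|^2+\|c_y\|^2+\|\gamma_{yy}\|^2\big)\,dt\le C\|v_0\|_H^2 .\label{diss}
\end{gather}
Moreover, there is a constant $c_+$, equal to $c_0$ if $\Sigma=\R$, such that
\begin{equation}\label{asy}
\lim_{t\to+\infty}\Big(\|u-\phi_{c(t,y)}(x-\gamma)\|_{H(x>c_1t)}+\|c-c_+\|_{L^\infty}+\|\gamma_y\|_{L^\infty}\Big)=0 .
\end{equation}
\end{theo}

On a cylinder, \eqref{orb} and the Poincar\'e inequality give orbital stability in the usual sense:
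$$
\sup_{t\ge0}\ \inf_{x_0\in\R}\|u(t)-\phi_{c_0}(\cdot-x_0)\|_H\le C\ell\,\|v_0\|_H .
$$
The question in \cite{RT} is formulated for a power nonlinearity. The answer depends on the power.

\begin{theo}[Instability in the quartic case]\label{thinst}
Replace $u^2$ by $u^4$ in \eqref{KPBBM}. Then the solitary waves of speed $1<c<3/2$ have an unstable mode for every sufficiently small $k\ne0$.
\end{theo}

These waves are stable in one dimension \cite{W}. The proof of Theorem \ref{thnl} has four steps.
\begin{enumerate}
\item[1.] An imaginary eigenvalue of $A_k$ corresponds to a linear wave which is totally reflected by the solitary wave. The behavior of this wave at the complex poles of $\phi$ forces the transverse frequency to be small compared with the temporal one.
\item[2.] Virial identities on the real line give the opposite inequality. Theorem \ref{thspec} follows by continuation from large $k$.
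\item[3.] The local speed and slope of the crest solve a viscous system. By \eqref{IN}, this system strictly dissipates an entropy, whatever the speed $c_0$.
\item[4.] The remainder is controlled by Theorem \ref{thspec} and by a monotonicity estimate, used with three different weights.
\end{enumerate}

\section{Absence of totally reflected waves}\label{secODE}

\begin{proposition}\label{noimag}
If $\sigma\in i\R$, $k\in\R$ and $(\sigma,k)\ne(0,0)$, then $\sigma$ is not an eigenvalue of $A_k$.
\end{proposition}

\subsection{Reduction to an ODE}
Suppose that $A_kv=\sigma v$ with $v\neq0$. In this section we use the notation
$$
x=\sqrt b\,z,\quad\sigma=i\omega(c-1)\sqrt b,\quad E=\frac{k^2}{b(c-1)},\quad a=b\omega,\quad W=\pa_x^{-2}v .
$$
After complex conjugation we may assume $\omega\ge0$, so that $0\le a\le\omega$. The function $W$ belongs to $H^\infty_{\alpha/\sqrt b}$ and solves
\begin{equation}\label{ode}
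W''''=iaW'''+UW''-i\omega W'+EW
\end{equation}
with $U=1-2Q$. For $U=1$, the function $e^{i\xi x}$ is a solution when $\xi$ is a root of
$$
P(\xi)=\xi^4-a\xi^3+\xi^2-\omega\xi-E=\xi(1+b\xi^2)\Big(\frac{\xi(1+\xi^2)}{1+b\xi^2}-\frac{E}{\xi(1+b\xi^2)}-\omega\Big).
$$
The last factor has a positive derivative on each half-line. Hence $P$ has exactly two real roots $r>0$ and $-s\le0$, with $P'(r)>0>P'(-s)$, and $s=0$ only if $E=0$. We call the other roots $\zeta$ and $\bar\zeta$, with $\Im\zeta>0$.

In the variables $e^{\mp x}$, equation \eqref{ode} has regular singular points at $x=\pm\infty$. By the Fuchs-Frobenius theory \cite[Chapter 4]{CL}, there is at each end a basis of solutions $e^{i\xi x}(1+O(e^{-|\Re x|/2}))$, $P(\xi)=0$, the estimate being uniform in horizontal strips. As $W$ decays at $+\infty$, we have
\begin{equation}\label{right}
W(x)=e^{i\zeta x}h(e^{-x}),\qquad\Re x>0,
\end{equation}
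where $h$ is holomorphic in the unit disc and $h(0)\ne0$. No logarithm occurs, because $P(\zeta+in)\neq0$ for $n\ge1$. It follows that $\Im\zeta>\alpha/\sqrt b$, and this excludes the mode $e^{i\zeta x}$ at $-\infty$. Thus, for some $\eta>0$,
\begin{equation}\label{left}
W(x)=A_+e^{irx}+A_-e^{-isx}+O(e^{\eta\Re x}),\qquad\Re x\to-\infty,\quad|\Im x|\le\pi,
\end{equation}
and this expansion may be differentiated.

Let $T=\tanh(x/2)$. We shall often use
\begin{equation}\label{TQ}
T'=Q/3,\qquad Q'=-TQ,\qquad T^2=1-\tfrac23Q,\qquad(TQ)'=Q(Q-1).
\end{equation}
If $\omega=0$, then $\zeta=i\lambda$ with $\lambda^4-\lambda^2=E>0$, so $\lambda>1$. One checks with \eqref{TQ} that the solution \eqref{right} is a multiple of
$$
e^{-\lambda x}\Big(T+\frac{1+2\lambda^2}{3\lambda}\Big).
$$
Since $1+2\lambda^2>3\lambda$, this contradicts \eqref{left}. Proposition \ref{noimag} is therefore a consequence of the next two lemmas. In both, $W$ is a nonzero solution of \eqref{ode} satisfying \eqref{right} and \eqref{left}.

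\begin{lem}\label{mono}
If $\omega>0$, then $10E\le a\omega$.
\end{lem}

\begin{lem}\label{vir}
If $\omega>0$, then $10E>a\omega$.
\end{lem}

From now on $\omega>0$. Dividing $P(r)-P(-s)=0$ by $r+s$, we get
$$
(r-s)(r^2+s^2+1)=a(r^2-rs+s^2)+\omega .
$$
Since $\frac12(r^2+s^2)\le r^2-rs+s^2\le r^2+s^2$, this yields
\begin{equation}\label{rs}
a/2<r-s\le\omega .
\end{equation}

\subsection{Fluxes}
Consider a solution of \eqref{ode} on a real interval, with any real coefficient $U$. Set $n_l=|W^{(l)}|^2$, $j_l=\Im\big(W^{(l+1)}\overline{W^{(l)}}\big)$, and
\begin{align*}
\cF_0&=2j_2+2Ej_0+\omega n_1-an_2,\\
\cF_1&=3n_2-n_1''+n_1-2aj_1+En_0,\\
\cF_2&=n_3-n_2+2\omega j_1+3En_1-En_0''.
\end{align*}
We multiply \eqref{ode} by $\overline{W''}$ and take the imaginary part, then by $\overline{W'}$ and by $\overline{W'''}$ and take real parts. This gives
\begin{equation}\label{flux}
\cF_0'=0,\qquad\cF_1'=(1-U)n_1',\qquad\cF_2'=(U-1)n_2'.
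\end{equation}
The imaginary part of the product with $\overline{W'}$ gives
\begin{equation}\label{jeq}
-j_1''+Uj_1=-j_2+Ej_0+\omega n_1+an_2-\tfrac a2n_1''.
\end{equation}
For $e^{i\xi x}$, with $\xi$ a real root of $P$, the three fluxes equal $\xi^2P'(\xi)$, $\xi P'(\xi)$ and $\xi^3P'(\xi)$ respectively. Suppose that $U-1$ decays exponentially and that the solution has an expansion of the form \eqref{left}. By \eqref{flux} the fluxes have limits at $-\infty$. The oscillating cross terms must then vanish, and each limit is the sum of the contributions of the two waves.

Our function $W$ decays at $+\infty$, so $\cF_0\equiv0$. Consequently
\begin{equation}\label{balance}
r^2P'(r)|A_+|^2=s^2|P'(-s)|\,|A_-|^2=:F\ge0 .
\end{equation}

\subsection{Proof of Lemma \ref{mono}}\label{secmono}
The function $W$ extends holomorphically to the strip $|\Im x|\le\pi$ minus the poles $\pm i\pi$ of $Q$. Let
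$$
Z_\pm(t)=e^{\pm\pi\zeta}\,W(t\pm i\pi).
$$
Both functions solve \eqref{ode} with $U$ replaced by
$$
U_*(t)=1+\frac3{\sinh^2(t/2)}=\frac{12}{t^2}+O(t^2),
$$
which is real on the real axis. By \eqref{right}, they coincide for $t>0$ with an exponentially decaying function $Z$. For $t<0$, $Z_+$ is the continuation of $Z$ below the origin and $Z_-$ its continuation above the origin. We shall compute the constant flux $\cF_0[Y]$ of the jump
$$
Y(t)=Z_+(t)-Z_-(t),\qquad t<0,
$$
at both ends of the half-line.

\emph{The flux at $-\infty$.} By \eqref{left}, $Y$ has an expansion of the same form, with amplitudes $2A_+\sinh\pi(\zeta-r)$ and $2A_-\sinh\pi(\zeta+s)$. Let $\xi_0=\Re\zeta$. From \eqref{balance} and $|\sinh(p+iq)|^2=\sinh^2p+\sin^2q$, we obtain
$$
\cF_0[Y]=4F\big(\sinh^2\pi(r-\xi_0)-\sinh^2\pi(s+\xi_0)\big).
$$
The sum of the roots of $P$ is $r-s+2\xi_0=a$. Hence, by \eqref{rs},
$$
(r-\xi_0)^2-(s+\xi_0)^2=(r+s)\big(2(r-s)-a\big)>0,
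$$
and therefore
\begin{equation}\label{Ypos}
\cF_0[Y]\ge0 .
\end{equation}

\emph{The flux at the origin.} The origin is a regular singular point with exponents $-1,0,1,6$. Thus $Z''$ is a convergent series $\sum_{n\ge-3}t^nq_n(\log t)$, where the $q_n$ are polynomials of bounded degree. We write the equation as
$$
\Big(\pa_t^2-\frac{12}{t^2}\Big)Z''=iaZ'''+O(t^2)Z''-i\omega Z'+EZ .
$$
The operator on the left maps $t^nq(\log t)$ to $t^{n-2}\big[(\pa+n+3)(\pa+n-4)q\big](\log t)$. Hence $q_{-3}$ is a constant, which we call $2\beta$, and $q_{-2},\dots,q_1$ are determined recursively. They are constant multiples of $\beta$, since the logarithms and the constants of integration in $Z'$ and $Z$ only appear from order $t^0$ on. The first two relations are
$$
-6q_{-2}=-3ia\,q_{-3},\qquad-10q_{-1}=-2ia\,q_{-2}.
$$
So $q_{-2}=ia\beta$ and $q_{-1}=-a^2\beta/5$. After two integrations we find, for $|\arg t|\le\pi$,
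\begin{equation}\label{Zexp}
Z=\beta\Big(\frac1t-\Big(ia+\frac{a^2}5t\Big)\log t+e_2t^2+e_3t^3\Big)+e_0+e_1t+O(|t|^{7/2}).
\end{equation}
Here the $e_l$ are constants, and the expansion may be differentiated. Only the logarithm and the remainder contribute to the jump:
$$
Y(t)=-2\pi a\beta\Big(1-\frac{ia}5t\Big)+O(|t|^{7/2}).
$$
Letting $t\to0^-$ in the definition of $\cF_0$, we get
\begin{equation}\label{Yzero}
\cF_0[Y]=\frac{4\pi^2}{25}\,a^3|\beta|^2\,(a\omega-10E).
\end{equation}

\emph{The residue does not vanish.} Suppose that $\beta=0$. By \eqref{Zexp}, $\cF_2[Z]$ tends to $E|e_1|^2$ and $U_*|Z''|^2$ tends to zero as $t\to0^+$. We integrate the last identity of \eqref{flux} over $(0,\infty)$ and obtain
$$
E|e_1|^2=\int_0^\infty U_*'\,|Z''|^2\,dt .
$$
Since $U_*'<0$, this forces $Z''=0$ and hence $W=0$. So $\beta\ne0$, and the lemma follows from \eqref{Ypos} and \eqref{Yzero}. \qed

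\subsection{Proof of Lemma \ref{vir}}
We assume $10E\le a\omega$ and show that $W'=0$, which is absurd. We write $\la f\ra=\int_\R Qf$ and $V=W''+TW'$, and we denote by $F_1$ and $F_2$ the limits of $\cF_1$ and $\cF_2$ at $-\infty$.

\emph{Four identities.} We multiply the last two equations of \eqref{flux} by $T$ and integrate by parts with \eqref{TQ}. Since
\begin{equation}\label{V}
\la|V|^2\ra=\la n_2+(2-\tfrac53Q)n_1\ra,
\end{equation}
the result is
\begin{align}
F_1&=\la|V|^2-\tfrac23aj_1+\tfrac13En_0\ra,\label{I1}\\
3F_2&=\la n_3+(6Q-7)n_2+2\omega j_1+3En_1+E(Q-1)n_0\ra.\label{I2}
\end{align}
Next we integrate \eqref{jeq} against $2Q$, use $-Q''+UQ=-Q^2$, and add $\pm\la\cF_0\ra=0$. This gives
\begin{align}
0&=\la2Qj_1+4Ej_0+(3\omega-a+aQ)n_1+an_2\ra,\label{I3}\\
0&=\la2Qj_1-4j_2+(\omega-a+aQ)n_1+3an_2\ra.\label{I4}
\end{align}

\emph{Bounds on the outgoing fluxes.} From $E=s^4+as^3+s^2+\omega s$ we get $s\le E/\omega\le a/10$. Moreover $r>a$, because $P(a)<0$. With \eqref{rs}, this yields
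\begin{equation}\label{small}
\frac sr\le\frac1{10},\quad r+s\le\frac65\omega,\quad|P'(-s)|=4s^3+3as^2+2s+\omega\ge s(12+34s^2).
\end{equation}
Equation \eqref{ode} reads $P(-i\pa_x)W=-2QW''$. If $P(\xi)=(\xi+s)P_1(\xi)$, then
$$
e^{isx}P(-i\pa_x)W=-i\big(e^{isx}P_1(-i\pa_x)W\big)'.
$$
Integrating over $\R$ and using \eqref{left}, we find $|P'(-s)A_-|=|g|$, where
$$
g=2\la e^{isx}W''\ra=2\la e^{isx}(T-is)W'\ra=\la e^{isx}(V-isW')\ra .
$$
The second expression follows from an integration by parts, and the third is the average of the first two. Since $\la1\ra=6$ and $\la T^2\ra=2$,
\begin{equation}\label{g}
|g|^2\le\min\Big(24\la n_2\ra,\ 8(1+3s^2)\la n_1\ra,\ 6\la|V|^2-2sj_1+s^2n_1\ra\Big).
\end{equation}
By \eqref{balance}, \eqref{small} and \eqref{g},
\begin{align}
F_1&=\frac{s(1+s/r)}{|P'(-s)|}|g|^2\le\frac{11\,|g|^2}{120+340s^2},\label{F1}\\
F_2&=\frac{s^2(r+s)}{|P'(-s)|}|g|^2\le\omega s\,\frac{48(1+3s^2)}{60+170s^2}\la n_1\ra\le E\la n_1\ra.\label{F2}
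\end{align}

\emph{The case $a\le3$.} Let $\tau=\frac2{15}a^2\in(0,\frac65]$. We add $\frac{2a}{15}$ times \eqref{I3} to \eqref{I1}. By \eqref{F1} and \eqref{g}, we have $F_1\le\frac{11}{20}\la|V|^2-2sj_1+s^2n_1\ra$. Also, since $j_0^2\le n_0n_1$,
$$
\tfrac13En_0+\tfrac{8a}{15}Ej_0\ge-12\big(\tfrac{2a}{15}\big)^2En_1\ge-\tfrac{2a}{15}\cdot\tfrac65\tau\omega\,n_1 .
$$
Using $\omega\ge a$ and $s\le a/10$, we arrive at
\begin{equation}\label{caseI}
\Big\la\tfrac9{20}|V|^2+\tau n_2+2a\Big(\tfrac2{15}Q+\tfrac{11s}{20a}-\tfrac13\Big)j_1+a^2p(\tau)n_1\Big\ra\le0,
\end{equation}
where $p(\tau)=\frac2{15}(2-\frac65\tau)-\frac{11}{2000}$. As $0<Q\le\frac32$, the coefficient of $2aj_1$ has modulus at most $\frac13$. Both $|V|^2n_1$ and $n_2n_1$ are at least $j_1^2$. Hence the integrand in \eqref{caseI} is at least
$$
a^2\Big(p(\tau)-\frac1{9(\frac9{20}+\tau)}\Big)n_1 .
$$
The concave function $(\frac9{20}+\tau)p(\tau)$ equals $0.117525$ at $\tau=0$ and $0.114125$ at $\tau=\frac65$. It is therefore larger than $\frac19$ on $[0,\frac65]$, and $W'=0$.

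\emph{The case $a\ge3$.} We add $3$ times \eqref{I1}, $b$ times \eqref{I2} and $\frac38ab$ times \eqref{I4}. The terms $-2aj_1$ and $2b\omega j_1$ cancel. The coefficient $E(1-b+bQ)$ of $n_0$ is nonnegative, and $3bF_2$ is absorbed thanks to \eqref{F2}. With \eqref{V}, there remains
\begin{multline*}
3F_1\ge\Big\la bn_3-\tfrac32abj_2+\big(3-7b+6bQ+\tfrac98a^2b\big)n_2+\tfrac34abQj_1\\
+\big(6-5Q+\tfrac38a^2(1-b+bQ)\big)n_1\Big\ra .
\end{multline*}
We now use
$$
n_3-\tfrac32aj_2\ge-\tfrac9{16}a^2n_2,\qquad6n_2+\tfrac34aj_1\ge-\tfrac3{128}a^2n_1,
$$
and $\frac38(1-b)+\frac{45}{128}bQ\ge\frac14Q$. Since $a^2\ge9$, we obtain
\begin{equation}\label{caseII}
3F_1\ge\big\la(3-\tfrac{31}{16}b)n_2+(6-\tfrac{11}4Q)n_1\big\ra\ge\tfrac{17}{16}\la n_2\ra+\tfrac{15}8\la n_1\ra .
\end{equation}
Together with \eqref{g} and \eqref{F1}, this gives
$$
\frac{107+51s^2}{384(1+3s^2)}\,|g|^2\le\frac{33}{120+340s^2}\,|g|^2 .
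$$
However,
$$
(107+51s^2)(120+340s^2)\ge12840+42500s^2>12672+38016s^2=33\cdot384(1+3s^2).
$$
Hence $g=0$. Then $F_1=0$, and \eqref{caseII} gives $W'=0$. This proves Lemma \ref{vir} and Proposition \ref{noimag}. \qed

\section{Proof of Theorem \ref{thspec} (spectral stability)}\label{secspec}

\subsection{The equation at infinity}\label{secinf}
We write $A_k=A_k^0-2J\phi$. The operator $v\mapsto J(\phi v)$ is compact on $L^2_\alpha$. The operator $A^0_k$ is unitarily equivalent to multiplication by
$$
\Lambda_k(\mu)=c\mu-\frac\mu{1-\mu^2}+\frac{k^2}{\mu-\mu^3},\qquad\mu=i\xi-\alpha,\quad\xi\in\R .
$$
We have $\Re(\mu-\mu^3)=-\alpha(1-\alpha^2+3\xi^2)$ and
$$
-\Re\frac\mu{1-\mu^2}=\alpha\frac{1-|\mu|^2}{|1-\mu^2|^2}\le\frac\alpha{1-\alpha^2}.
$$
Consequently
\begin{equation}\label{symbol}
\Re\Lambda_k(\mu)\le-\alpha\Big(c-\frac1{1-\alpha^2}\Big)-k^2\,\frac{\alpha(1-\alpha^2)}{|\mu-\mu^3|^2},
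\end{equation}
and the first term is negative because $\alpha^2<b$.

This holds for every $\alpha\in(0,\sqrt b)$. So, for $\Re\sigma>0$ and $k\ne0$, the characteristic polynomial $(\mu-\mu^3)(\Lambda_k(\mu)-\sigma)$ of \eqref{mode} at infinity has no root with $-\alpha\le\Re\mu\le0$. A solution of \eqref{mode} is therefore in $L^2$ if and only if it is in $L^2_\alpha$. Thus the unstable modes are exactly the eigenfunctions of $A_k$, $k\neq0$, with $\Re\sigma>0$.

\subsection{Continuation from large frequencies}
By \eqref{symbol}, $(\sigma-A^0_k)^{-1}$ is bounded uniformly in $k$ on a half-plane $\{\Re\sigma\ge-\sigma_0\}$, $\sigma_0>0$. By dominated convergence, it tends strongly to zero there as $|\sigma|+|k|\to\infty$. By compactness, $(\sigma-A_k^0)^{-1}J\phi$ tends to zero in norm. Hence the resolvent of $A_k$ exists and is uniformly bounded outside a compact set of $(\sigma,k)$. By the analytic Fredholm theorem, the spectrum in $\{\Re\sigma>-\sigma_0\}$ consists of isolated eigenvalues of finite multiplicity.

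Since $A_k-A_0=k^2M^{-1}\pa^{-1}$ is bounded, Proposition \ref{noimag} shows that the total multiplicity of the eigenvalues in $\{\Re\sigma>0\}$ is locally constant for $k\ne0$. It vanishes for large $|k|$, hence for all $k\neq0$. It also vanishes for $k=0$, since such an eigenvalue would persist for small $k$.

Finally, we recall the Gearhart-Pr\"uss theorem \cite{Pr}: a $C_0$ semigroup on a Hilbert space decays exponentially if the resolvent of its generator exists and is bounded on $\{\Re\sigma\ge0\}$. This ends the proof of Theorem \ref{thspec}. \qed

\subsection{Estimates which are uniform in $k$}

\begin{proposition}\label{lin}
There exist $k_*\in(0,1]$, $C_*>0$ and, for each $k_0>0$, a constant $C(k_0)$ such that every solution of $v_t=A_kv+f$ on $[0,t_*]$ satisfies
$$
\int_0^{t_*}|v|_\alpha^2\,dt\le C\Big(|v(0)|_\alpha^2+\int_0^{t_*}|f|^2_\alpha\,dt\Big)
$$
in the following two cases:
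\begin{enumerate}
\item[i)] $|k|\ge k_0$, with $C=C(k_0)$;
\item[ii)] $|k|\le k_*$ and $(v,M\psi)=0$ on $[0,t_*]$, with $C=C_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
In case i), we have just seen that the resolvent is bounded on $\{\Re\sigma\ge0\}$, uniformly for $|k|\ge k_0$. Subtracting $e^{tA_k^0}v(0)$, which decays uniformly by \eqref{symbol}, we reduce to $v(0)=0$. We extend $f$ by zero and conclude by the Laplace transform and Plancherel's identity.

In case ii), choose $h\in C_c^\infty$ with $(h,M\phi)=1$ and $(h,M\psi)=2$. Then $v$ also solves the equation with $A_k$ replaced by $\tilde A_k=A_k-(\cdot,M\psi)h$. We claim that $\tilde A_0$ has no eigenvalue with $\Re\sigma\ge0$. Let $\tilde A_0w=\sigma w$, $X_1=(w,M\phi)$ and $X_2=(w,M\psi)$. By \eqref{psi},
$$
\sigma X_1=-X_2,\qquad\sigma X_2=X_1-2X_2 .
$$
So $(\sigma+1)^2X_2=0$, whence $X_2=0$ and $A_0w=\sigma w$. By Theorem \ref{thspec}, either $w=0$, or $\sigma=0$ and $Lw=0$. In the latter case $w$ is a multiple of $\phi'$, and $X_2=0$ gives $w=0$ by \eqref{psi}. This proves the claim.

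As $\tilde A_0-A_0^0$ is compact, the resolvent of $\tilde A_0$ is bounded on $\{\Re\sigma\ge0\}$. By a Neumann series, so is that of $\tilde A_k$, uniformly for small $k$. We conclude as in case i).
\end{proof}

\section{The Cauchy problem and a monotonicity estimate}\label{sectools}

\subsection{Proof of Proposition \ref{wp}}
We have $\|e^{it\pa_y^2}f\|_{L^4([0,1]\times\Sigma)}\le C_\Sigma\|f\|$, by the Strichartz estimate on the line and by Zygmund's estimate \cite{Z} on the circle. Rescaling time, we get
$$
\|e^{it\pa_y^2/(\xi+\xi^3)}f\|_{L^4([0,1]\times\Sigma)}\le C_\Sigma(1+|\xi|)^{3/4}\|f\| .
$$
The embedding $\dot H^{1/4}(\R)\subset L^4(\R)$ and Minkowski's inequality then yield
$$
\|S(t)v_0\|_{L^4([0,1]\times\R\times\Sigma)}\le C_\Sigma\|v_0\|_H .
$$
The operator $J$ maps $L^2$ into $H$. Hence, for $t_*\le1$, the norm of the integral term of \eqref{duh} in $C([0,t_*];H)\cap L^4$ is at most
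$$
C_\Sigma\|2\Phi v+v^2\|_{L^1L^2}\le C\big(t_*\|v\|_{L^\infty H}+t_*^{1/2}\|v\|_{L^4}^2\big).
$$
The contraction principle gives local existence, uniqueness and continuous dependence, on an interval depending only on $\|v_0\|_H$. Applying the same estimate to derivatives, we see that $H^\infty$ regularity persists on this interval. The assertions on $\pa_x^{-1}v$ and $v_t$ then follow from \eqref{duh}. For $v_0\in\pa_xH^\infty$ we have $\frac d{dt}\|v\|_H^2=-2\int\Phi_xv^2$. Such data are dense, so all solutions are global, and the norm is conserved if $\Phi=0$.

Let $v_1$ be the solution with $\Phi=0$ and $v_1+\tilde v$ the solution with $\Phi=\phi_c(x-ct)$. Then
$$
\tilde v=-\int_0^tS(t-t')J\big(p\,\tilde v+2\Phi v_1\big)\,dt',\qquad p=\tilde v+2\Phi+2v_1 .
$$
For $t\ge0$, the symbol of $S(t)$ is holomorphic in $0<\Im\xi\le\alpha$, and it is bounded there by $e^{c\alpha t}$ because of \eqref{symbol}. By the Paley-Wiener theorem, $S(t)$ is a semigroup on $H^n\cap H^n_\alpha$. The coefficient $p$ is bounded with all its derivatives, locally in time. So this linear equation for $\tilde v$ can be solved by iteration in $C([0,\infty);H^n\cap H^n_\alpha)$ for every $n$. The time derivative is then controlled by the equation. \qed

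\subsection{The monotonicity estimate}
We use the weights
$$
\chi_1=1+\tanh\alpha x,\quad\rho_1=\sech\alpha x,\qquad\chi_2=\tfrac12e^{2\alpha x},\quad\rho_2=e^{\alpha x},
$$
for which $\chi_j'=\alpha\rho_j^2$ and $|\rho_j'|\le\alpha\rho_j$. Let $\Gamma(t,y)$ be a $C^1$ function which, locally in time, is bounded together with its first derivatives. We put $\chi=\chi_j(x-\Gamma)$, $\rho=\rho_j(x-\Gamma)$, $e(v)=v^2+v_x^2$ and
$$
[v,w]_j^2=\int\rho^2\big(e(v)+w^2\big)\,dx\,dy .
$$
We consider the system
\begin{equation}\label{sys}
Mv_t+(v+v^2+f)_x+w_y+g=0,\qquad w_x=v_y+h .
\end{equation}
We assume that $v$, $v_t$, $w$, $f$, $g$ and $h$ are continuous in time with values in $H^\infty$ if $j=1$, and in $H^\infty_\alpha$ if $j=2$.

\begin{lem}\label{monot}
Let $c_2>1$. If $\alpha$ is small enough, there exist $\eps_1,\kappa,C>0$, independent of $\Sigma$, such that the following holds when $\|v\|_H+\|\Gamma_y\|_{L^\infty}\le\eps_1$. For every $\tilde v\in H$,
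\begin{equation}\label{prod}
\|\rho v\tilde v\|\le C\big([v,w]_j+\|\rho h\|\big)\|\tilde v\|_H .
\end{equation}
Moreover,
\begin{multline}\label{virial}
\frac12\frac d{dt}\int\chi e(v)+\frac12\int(\Gamma_t-c_2)\chi'e(v)+\kappa[v,w]_j^2\\
\le-\int\chi(vf_x+vg+wh)+C\int\rho^2(f^2+g^2+h^2).
\end{multline}
\end{lem}

\begin{proof}
The second equation of \eqref{sys} gives
$$
\frac12\pa_y\int\rho^2v^2\,dx=\int\big(\rho\rho_yv^2-w(\rho^2v)_x-\rho^2vh\big)\,dx .
$$
Since $\Sigma$ has length at least one, $\|\rho v\|_{L^\infty_yL^2_x}\le C([v,w]_j+\|\rho h\|)$. As $H\subset L^2_yL^\infty_x$, we obtain \eqref{prod}.

Let $B=1-M^{-1}=-\pa_xJ$ and $G=-(v^2+f)_x-g$. We have
$$
\frac12\frac d{dt}\int\chi e(v)=-\frac12\int\Gamma_t\chi'e(v)+\int\chi vMv_t-\int\chi'vv_{xt},
$$
and $v_{xt}=Bv-Jw_y+JG$. In the two terms containing $w_y$, we integrate by parts in $y$, substitute $v_y=w_x-h$, and integrate by parts in $x$. The right-hand side becomes
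\begin{multline*}
-\frac12\int\chi'\big(\Gamma_te(v)-v^2+w^2+2vBv+2wBw+2\Gamma_yvw\big)+\int\chi''(\Gamma_yv+w)Jw\\
+\int\chi(vG-wh)+\int\chi'(hJw-vJG).
\end{multline*}
The kernels of $M^{-1}$ and $J$ have modulus $\frac12e^{-|x|}$. So $\rho M^{-1}\rho^{-1}$ and $\rho J\rho^{-1}$ have norm at most $(1-\alpha)^{-1}$ on $L^2$. In particular $\int\rho^2vBv\ge-\frac\alpha{1-\alpha}\|\rho v\|^2$, and likewise for $w$. Since $|\chi''|\le2\alpha\chi'$, the first line is at most
$$
-\frac12\int(\Gamma_t-c_2)\chi'e(v)-\frac\alpha2\Big(\min(c_2-1,1)-C_0(\alpha+\eps_1)\Big)[v,w]_j^2,
$$
with an absolute constant $C_0$. In the second line, we use
$$
\int\chi vG=\frac23\int\chi'v^3-\int\chi v(f_x+g),\qquad JG=B(v^2+f)-Jg .
$$
The terms containing $v^2$ are bounded by $C\|\rho v\|\,\|\rho v^2\|$, to which we apply \eqref{prod}. Young's inequality gives \eqref{virial} when $\alpha$ and $\eps_1$ are small.
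\end{proof}

\section{Proof of Theorem \ref{thnl} (nonlinear stability)}\label{secnl}

Let $c_2=(1+c_1)/2$, $\phi_0=\phi_{c_0}$ and $\delta=\|v_0\|_H$. In this section $b,L,\psi,I,K,\dot I,\dot N,\nu$ refer to the speed $c_0$. We fix $\alpha\le\sqrt b/4$ so that Lemma \ref{monot} applies. Until Section \ref{secend}, we assume that $v_0\in\pa_xH^\infty$.

\subsection{Decomposition of the solution}
We use the profiles of the oblique solitary waves,
$$
\phi_{c,\theta}(z)=(c-1-\theta^2)\,Q\Big(\sqrt{1-\tfrac{1+\theta^2}c}\;z\Big),\qquad cM\phi_{c,\theta}=(1+\theta^2)\phi_{c,\theta}+\phi_{c,\theta}^2 .
$$
They are even in $z$ and in $\theta$. For $(c,\theta)$ near $(c_0,0)$, they are $O(e^{-3\alpha|z|})$ together with all their derivatives.

Let $k_0\le k_*$ be a small positive number, to be chosen. Let $\Pi$ be the projection on the transverse frequencies $|k|\le k_0$, and $\cY=\Pi L^2(\Sigma;\R)$. Until $k_0$ is fixed, implicit constants are independent of it. They never depend on $\Sigma$. We have
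\begin{equation}\label{bern}
\|f\|_{L^\infty}\lesssim\|f\|,\quad\|f_y\|\le k_0\|f\|\quad(f\in\cY),\qquad\|\Pi f\|\lesssim\|f\|_{L^1}.
\end{equation}
Let $v_1$ be the solution of \eqref{KPBBM} with data $v_0$, so that $\|v_1(t)\|_H=\delta$. For $c-c_0$ and $\gamma-c_0t$ in $\cY$, we set
$$
\theta=\gamma_y,\quad z=x-\gamma,\quad\phi=\phi_{c,\theta}(z),\qquad u=\phi+v,\quad v=v_1+v_2 .
$$
From now on, $\psi$, $\phi_0$ and the weight in $\|\cdot\|_\alpha$ are functions of $z$. The projection $\Pi$ and the derivatives $\phi_t$, $\phi_y$ are taken at fixed $z$. We impose
\begin{equation}\label{orth}
\Pi(v,M\phi)=0,\qquad\Pi(v_2,M\psi)=0,
\end{equation}
and we measure the size of the decomposition by
$$
\mathcal E=\delta+\|c-c_0\|+\|\theta\|+\|v\|_H+\|v_2\|_\alpha+\|\pa_zv_2\|_\alpha .
$$

By Proposition \ref{wp}, the left-hand sides of \eqref{orth} define a $C^1$ function of $(t,c-c_0,\gamma-c_0t)$ with values in $\cY^2$. By \eqref{psi} and \eqref{bern}, its differential with respect to the last two variables is $-\dot N\,\mathrm{Id}+O(\mathcal E)$. Its value at $(0,0,0)$ is $O(\delta)$. The implicit function theorem thus provides a $C^1$ solution of \eqref{orth} for small times, with $\mathcal E(0)\lesssim\delta$. It also extends this solution beyond any time at which $\mathcal E$ is small.

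\subsection{The equations for the remainder}
Let $m=\gamma_t-c$ and
$$
w=\pa_x^{-1}u_y+\theta\phi,\qquad w_1=\pa_x^{-1}\pa_yv_1,\qquad w_2=w-w_1-\pa^{-1}\phi_y .
$$
Then $v,v_1,w,w_1\in H^\infty$ and $v_2,w_2\in H^\infty_\alpha$. Define
$$
\cR_0=M\phi_t-mM\phi'-\theta_y\phi-\theta\phi_y,\qquad\cR=\cR_0-\theta\phi_y+\pa^{-1}\phi_{yy}.
$$
Using the equation of $\phi_{c,\theta}$, we find that in the variables $(t,x,y)$ the system \eqref{sys} is satisfied by
\begin{align}
&(v_1,w_1)&&\text{with } f=g=h=0,\label{s1}\\
&(v_2,w_2)&&\text{with } f=2\phi v+2v_1v_2,\quad g=\cR,\quad h=0,\label{s2}\\
&(v,w)&&\text{with } f=2\phi v,\quad g=\cR_0,\quad h=\phi_y.\label{s3}
\end{align}
With $\Gamma=\gamma$, we introduce
\begin{gather*}
d_0=\|c_y\|+\|\theta_y\|,\qquad d_1=[v_1,w_1]_1,\qquad d_2=[v_2,w_2]_2,\qquad d_\flat=\|\Pi v_2\|_\alpha,\\
\cD=d_0+d_1+d_2+\|m\|+\|c_t\| .
\end{gather*}
The main point is the following a priori estimate.

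\begin{proposition}\label{apriori}
There exist $k_0$, $\eps$ and $C$ such that, if the decomposition exists on $[0,t_*]$ and satisfies $\mathcal E\le\eps$ there, then
$$
\sup_{[0,t_*]}\mathcal E^2+\int_0^{t_*}\cD^2\,dt\le C\delta^2 .
$$
\end{proposition}

In the proof we shall use that $d_0\lesssim\eps$ and $\|\theta_t\|=\|c_y+m_y\|\le\cD$.

We also need the equations in the variables $(t,z,y)$. Let $q_j=w_j+\theta v_j$ and $q=q_1+q_2$. In these variables $\pa_zq_j=\pa_yv_j$, so that $q_2=\pa^{-1}\pa_yv_2$. With $L_{c,\theta}=cM-1-\theta^2-2\phi$, the sum of \eqref{s1} and \eqref{s2} reads
\begin{equation}\label{eqv}
Mv_t-(L_{c,\theta}v-v^2)_z-mMv_z+(q-2\theta v)_y+\theta_yv+\cR=0 .
\end{equation}
Similarly, \eqref{s2} reads
\begin{equation}\label{eqv2}
\pa_tv_2=M^{-1}(\pa_zL-\pa^{-1}\pa_y^2)v_2-M^{-1}\cR+G,
\end{equation}
where
\begin{multline*}
G=(c-c_0+m)\pa_zv_2+\theta_yM^{-1}v_2\\
+J\big(2\theta q_2-\theta^2v_2-2\phi v_1-2(\phi-\phi_0)v_2-(2v_1+v_2)v_2\big).
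\end{multline*}
We have $\|m\pa_zv_2\|_\alpha\lesssim\eps\|m\|$, and the last product in $G$ is controlled by \eqref{prod}. Hence
\begin{equation}\label{G}
\|G\|_\alpha\lesssim d_1+\eps\cD .
\end{equation}
Finally, \eqref{bern} and $\pa_\theta\phi=O(\theta)$ give
\begin{equation}\label{R}
\big\|\cR-\big(c_tM\pa_c\phi_0-mM\phi_0'-\theta_y\phi_0\big)\big\|_\alpha\lesssim k_0d_0+\eps\cD .
\end{equation}

\subsection{The modulation equations}
Let $\mathsf I=\int\phi\,dz$, $\mathsf K=(\phi,\phi)$ and $\mathsf N=\frac12(\phi,M\phi)$, which are functions of $(c,\theta)$. The action
$$
\mathsf S=c\mathsf N-\tfrac12(1+\theta^2)\mathsf K-\tfrac13\int\phi^3\,dz
$$
satisfies $\pa_c\mathsf S=\mathsf N$ and $\pa_\theta\mathsf S=-\theta\mathsf K$. We define the entropy
$$
\eta=(c-c_0)\mathsf N-\mathsf S+\mathsf S(c_0,0)=\tfrac12\dot N(c-c_0)^2+\tfrac12K\theta^2+O(|c-c_0|^3+|\theta|^3).
$$

\begin{lem}\label{modul}
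If $\mathcal E\le\eps$ and $\eps$ is small, then
\begin{gather}
\|m\|+\|c_t\|+\|\cR\|_\alpha\lesssim d_0+d_1+k_0d_\flat+\eps\cD,\label{mod1}\\
\frac d{dt}\int_\Sigma\eta+\frac{I\dot I}2\|c_y\|^2+\nu K\|\theta_y\|^2\lesssim d_0(d_1+k_0d_0+k_0d_\flat)+\eps\cD^2 .\label{mod2}
\end{gather}
\end{lem}

\begin{proof}
We apply $\Pi(\cdot,M\psi)$ to \eqref{eqv2}. By \eqref{orth} and \eqref{psi},
$$
\Pi(\cR,\psi)=\Pi(v_2,M\phi_0)-(\pa^{-1}\pa_y^2\Pi v_2,\psi)+\Pi(G,M\psi).
$$
By the first condition in \eqref{orth}, the first term on the right equals
$$
-\Pi(v_1,M\phi)-\Pi(v_2,M(\phi-\phi_0)),
$$
whose norm is $O(d_1+\eps\cD)$. From \eqref{psi}, \eqref{G} and \eqref{R}, we deduce
\begin{equation}\label{meq}
\|m-\nu\theta_y\|\lesssim d_1+k_0d_0+k_0d_\flat+\eps\cD .
\end{equation}

Next we pair \eqref{eqv} with $\phi$. We have $L_{c,\theta}\phi'=0$ and, since $\phi$ is even,
$$
(\cR,\phi)=\mathsf N_t-(\theta\mathsf K)_y-\tfrac12\mathsf I\,\mathsf I_{yy}.
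$$
Using \eqref{orth} again, we obtain
\begin{equation}\label{ceq}
\Pi\Big(\mathsf N_t-\big(\theta\mathsf K+\tfrac12\mathsf I\,\mathsf I_y-\mathcal T\big)_y-\mathcal N\Big)=0,
\end{equation}
where $\mathcal T=(q-2\theta v,\phi)$ and
$$
\mathcal N=(v,M\phi_t)-m(v,M\phi')+(v^2,\phi')+(q-2\theta v,\phi_y)-\theta_y(v,\phi)-\tfrac12\mathsf I_y^2 .
$$
Each term of $\mathcal N$ is a product of two factors controlled by $\cD$, and one of them is also $O(\eps)$. Moreover,
$$
\Pi\mathcal T=\Pi(w_1,\phi)+(\pa^{-1}\pa_y\Pi v_2,\phi_0)+O(\eps\cD)
$$
in $L^2(\Sigma)$. Therefore
\begin{equation}\label{NT}
\|\mathcal N\|_{L^1}\lesssim\min(\cD^2,\eps\cD),\qquad\|\Pi\mathcal T\|\lesssim d_1+k_0d_\flat+\eps\cD .
\end{equation}
Since $\|\mathsf N_t-\dot Nc_t\|\lesssim\eps\cD$, the bound on $c_t$ in \eqref{mod1} follows from \eqref{ceq}, \eqref{NT} and \eqref{bern}. The bounds on $m$ and $\cR$ follow from \eqref{meq} and \eqref{R}.

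Finally, $\eta_t=(c-c_0)\mathsf N_t+\theta\mathsf K(c_y+m_y)$. As $c-c_0\in\cY$, we may test \eqref{ceq} against it. The two terms $\int\theta\mathsf Kc_y$ cancel exactly, and
$$
\frac d{dt}\int\eta=-\frac12\int\mathsf I\,\mathsf I_yc_y-\int(\theta\mathsf K)_ym+\int c_y\,\Pi\mathcal T+\int(c-c_0)\mathcal N .
$$
In $L^2(\Sigma)$ we have $\mathsf I\,\mathsf I_y=I\dot Ic_y+O(\eps d_0)$ and $(\theta\mathsf K)_y=K\theta_y+O(\eps d_0)$. So \eqref{mod2} follows from \eqref{meq} and \eqref{NT}.
\end{proof}

\subsection{Proof of Proposition \ref{apriori}}
We denote the norm of $L^2(0,t_*)$ by $|\cdot|_*$, and we set $X^2=\delta^2+\eps|\cD|_*^2$.

\emph{The free part.} We have $\gamma_t-c_2\ge m$ if $\eps$ is small. Since $\int\rho_j^2e(v_j)\lesssim\eps d_j$, it follows that
\begin{equation}\label{speed}
\int(\gamma_t-c_2)\chi_j'e(v_j)\ge-C\eps\cD^2,\qquad j=1,2 .
\end{equation}
Lemma \ref{monot}, applied to \eqref{s1} with $j=1$ and $\Gamma=\gamma$, then gives $|d_1|_*\lesssim X$.

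\emph{The low frequencies.} We take the Fourier transform of \eqref{eqv2} in $y$. Thanks to \eqref{orth}, Proposition \ref{lin} ii) applies for $|k|\le k_0$. With \eqref{G} and \eqref{mod1}, it yields
$$
|d_\flat|_*\lesssim|d_0|_*+k_0|d_\flat|_*+X .
$$
Since $I\dot I>0$ and $\nu>0$, the estimate \eqref{mod2} gives
$$
\sup_{[0,t_*]}\big(\|c-c_0\|^2+\|\theta\|^2\big)+|d_0|_*^2\lesssim k_0\big(|d_0|_*^2+|d_\flat|_*^2\big)+X^2 .
$$
The constants are independent of $k_0$. We now fix $k_0$ so small that the terms with a factor $k_0$ are absorbed. Using \eqref{mod1} once more, we get
$$
\sup_{[0,t_*]}\big(\|c-c_0\|+\|\theta\|\big)+\big|\,d_0+\|m\|+\|c_t\|+\|\cR\|_\alpha\big|_*\lesssim X .
$$

\emph{The localized part.} Both cases of Proposition \ref{lin} together now give $\big|\,\|v_2\|_\alpha\big|_*\lesssim X$. We apply Lemma \ref{monot} to \eqref{s2}, with $j=2$ and $\Gamma=\gamma$. By \eqref{prod} and an integration by parts,
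$$
\|f\|_\alpha\lesssim d_1+\|v_2\|_\alpha+\eps d_2,\qquad\Big|\int\chi v_2(f_x+\cR)\Big|\lesssim d_2\big(\|f\|_\alpha+\|\cR\|_\alpha\big).
$$
In view of \eqref{speed}, we obtain
$$
\sup_{[0,t_*]}\big(\|v_2\|_\alpha+\|\pa_zv_2\|_\alpha\big)+|d_2|_*\lesssim X .
$$
Altogether $|\cD|_*^2\lesssim\delta^2+\eps|\cD|_*^2$. We fix $\eps$ small and conclude that $|\cD|_*+X\lesssim\delta$.

\emph{The whole remainder.} We apply Lemma \ref{monot} to \eqref{s3}, with $j=1$ and $\Gamma=x_0+c_2t$. The functions $f,g,h$ of \eqref{s3} are localized near $z=0$, and $\|\rho_1(z)w\|\lesssim\cD$ because $w=w_1+w_2+\pa^{-1}\phi_y$. So the right-hand side of \eqref{virial} is $O(\cD^2)$, uniformly in $x_0$. For $t_0\le t$ we thus have
\begin{equation}\label{whole}
\int\chi_1(x-x_0-c_2t)\,e(v(t))\le\int\chi_1(x-x_0-c_2t_0)\,e(v(t_0))+C\int_{t_0}^t\cD^2 .
\end{equation}
Taking $t_0=0$ and letting $x_0\to-\infty$, we get $\|v(t)\|_H\lesssim\delta$. \qed

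\subsection{Asymptotic stability (end of the proof of Theorem \ref{thnl})}\label{secend}
If $\delta_0$ is small, Proposition \ref{apriori} improves the bound $\mathcal E\le\eps$ to $\mathcal E\le\eps/2$. It also bounds $(c-c_0,\gamma-c_0t)$ in $H^1(0,t_*;\cY^2)$, so the parameters have limits at the end of any bounded interval of existence. Hence the decomposition is global and
\begin{equation}\label{glob}
\sup_{t\ge0}\mathcal E^2+\int_0^\infty\cD^2\,dt\le C\delta^2 .
\end{equation}

Now let $v_0\in H$, and approximate it by data $v_0^n\in\pa_xH^\infty$. Along a subsequence, $(c^n-c_0,\gamma^n-c_0t)$ converges weakly in $H^1(0,t_*;\cY^2)$ for every $t_*$. For each $t$ it then converges weakly in $\cY^2$, hence pointwise in $y$ with all derivatives. This defines $c$, $\gamma$ and $v$. By Proposition \ref{wp}, $v^n(t)$ tends weakly to $v(t)$ in $H$. Since
$$
\|\phi_{c,\theta}-\phi_0\|_H\lesssim\|c-c_0\|+\|\theta\|,
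$$
the estimates \eqref{orb} and \eqref{diss} follow from \eqref{glob} and \eqref{bern}.

By Helly's theorem, we may also assume that $\int_0^t(\cD^n)^2$ converges for every $t$ to a bounded nondecreasing function $\Theta(t)$. For fixed $t_0$, the sequence $v^n(t_0)$ is the sum of $u^n(t_0)-\phi_{c_0}(x-c_0t_0)$, which converges in $H$, and of a sequence which is bounded in $H^1_\alpha$. So the first term on the right of \eqref{whole} tends to zero as $x_0\to+\infty$, uniformly in $n$. We let $n$, then $t$, then $x_0$ tend to infinity. Since $c_2<c_1$, we find
$$
\limsup_{t\to\infty}\|v(t)\|^2_{H(x>c_1t)}\le C\big(\Theta(\infty)-\Theta(t_0)\big).
$$
The right-hand side tends to zero as $t_0\to\infty$.

By \eqref{diss} and \eqref{bern}, $c_y$ and $\theta_y$ belong to $H^1(0,\infty;\cY)$, so their norms tend to zero. If $\Sigma=\R$, interpolation with \eqref{orb} gives $\|c-c_0\|_{L^\infty}+\|\theta\|_{L^\infty}\to0$. If $\Sigma$ is a circle, the oscillations of $c$ and $\theta$ tend to zero, and $\theta$ has mean zero. Moreover, by \eqref{ceq} and \eqref{NT} for the approximating solutions, $\int_\Sigma\mathsf N\,dy$ has bounded variation in time. Since $\dot N>0$, it follows that $c$ converges uniformly to a constant $c_+$. In both cases
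$$
\|\phi_{c,\theta}-\phi_{c,0}\|_H\lesssim\|\theta\|_{L^\infty}\|\theta\|\to0,
$$
and \eqref{asy} follows. This completes the proof of Theorem \ref{thnl}. \qed

\section{Proof of Theorem \ref{thinst} (the quartic equation)}

The solitary wave is now $\phi=(c-1)^{1/3}Q_4(\sqrt b\,x)$, where $Q_4$ is the positive even decaying solution of $Q_4''=Q_4-Q_4^4$. Accordingly $L=cM-1-4\phi^3$. We define $I$, $K$, $N$, $\psi$ and $A_k$ from $\phi$ as before. Up to positive constants, $I$, $K$ and $\int\phi'^2$ are equal to
$$
(c-1)^{-1/6}c^{1/2},\qquad(c-1)^{1/6}c^{1/2},\qquad(c-1)^{7/6}c^{-1/2}.
$$
Hence $\dot N>0$ for all $c>1$, whereas $\dot I<0$ for $1<c<3/2$.

The relations \eqref{psi} and Section \ref{secinf} remain valid. In particular, zero is an isolated eigenvalue of $A_0$ of finite multiplicity. The kernel is spanned by $\phi'$, and $A_0\pa_c\phi=-\phi'$. The Jordan chain stops there, because the range of $A_0$ is orthogonal to $M\phi$ while $(\pa_c\phi,M\phi)=\dot N\ne0$. By \eqref{psi}, the spectral projection is
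$$
P_0v=\dot N^{-1}\big((v,M\phi)\,\pa_c\phi-(v,M\psi)\,\phi'\big).
$$
By analytic perturbation theory \cite[Chapters II and VII]{Ka}, the sum of the two eigenvalues of $A_k=A_0+k^2M^{-1}\pa^{-1}$ near zero is $k^2\operatorname{tr}(P_0M^{-1}\pa^{-1})+O(k^4)$. For $1<c<3/2$,
$$
\operatorname{tr}(P_0M^{-1}\pa^{-1})=\frac{(\pa^{-1}\pa_c\phi,\phi)-(\phi,\psi)}{\dot N}=-\frac{I\dot I}{\dot N}+\frac{K\dot I^2}{2\dot N^2}>0 .
$$
So one of these eigenvalues has a positive real part for small $k\ne0$. By Section \ref{secinf}, its eigenfunction is an unstable mode. \qed

\subsection*{Final remark}
Theorem \ref{thinst} is the counterpart of the long wave instability found in \cite{KTN} for generalized KP equations. We have not treated the cubic equation, nor the quartic one for $c\ge3/2$. The arguments of Section \ref{secODE} use the explicit form of the quadratic solitary wave, and they would have to be modified in these cases.

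\end{document}
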